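\documentclass[12pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\B{{\mathcal B}}
\def\E{{\mathcal E}}
\def\G{{\mathcal G}}
\def\N{{\mathcal N}}
\def\A{{\mathsf A}}
\def\HS{{\mathrm{HS}}}
\def\mmid{m_{\mathrm{mid}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\jp}[1]{\langle #1\rangle}

\title[Ergodic averages for two commuting transformations]{Jump and variation-norm estimates for ergodic averages of two commuting transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the ergodic bilinear averages of any two commuting measure-preserving transformations converge almost everywhere. Their $r$-variation norms obey $L^{p_1}\times L^{p_2}\to L^q$ bounds for all $r>2$ and all H\"older exponents with $1<p_1,p_2,q<\infty$, and neither range can be enlarged. At the endpoint $r=2$ we prove the jump inequality. For a transformation and its inverse, both estimates hold throughout the range $q>2/3$ of the bilinear maximal theorem. The main new ingredients are two Bessel-type inequalities for integral operators whose kernels may change from one scale to the next.
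\end{abstract}

\maketitle

\section{Introduction}

Let $T_1,T_2$ be commuting measure-preserving transformations of a $\sigma$-finite measure space $(X,\mu)$. We study the averages
\[
M_k[f_1,f_2](x)=\frac1k\sum_{n=0}^{k-1}f_1(T_1^nx)f_2(T_2^nx)\qquad(k=1,2,\dots).
\]
When $T_2=T_1^{-1}$, Bourgain \cite{B90} proved almost everywhere convergence for bounded functions on a probability space. Lacey's maximal theorem \cite{L} extends this to $L^{p_1}\times L^{p_2}$ whenever
\begin{equation}\label{e.hexagon}
\frac1q=\frac1{p_1}+\frac1{p_2},\qquad \frac23<q<\infty,\qquad 1<p_1,p_2\le\infty .
\end{equation}
For a general commuting pair, convergence in norm goes back to Conze--Lesigne \cite{CL}, but almost everywhere convergence has remained open; see the discussion in \cite{BD}. We prove it here, in a quantitative form, for
\begin{equation}\label{e.triangle}
\frac1q=\frac1{p_1}+\frac1{p_2},\qquad 1<p_1,p_2,q<\infty .
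\end{equation}

For a sequence $a$ and $\lambda>0$, let $\N_\lambda(a)$ be the supremum of those $\ell$ for which there are $s_1<t_1\le s_2<\dots\le s_\ell<t_\ell$ with $|a(t_j)-a(s_j)|\ge\lambda$ for all $j$.

\begin{theorem}\label{t.convergence}
Assume \eqref{e.triangle} and let $f_i\in L^{p_i}(X)$. For almost every $x$ the sequence $(M_k[f_1,f_2](x))_{k\ge1}$ converges, and for each $r>2$ its number of $\lambda$-jumps is $O(\lambda^{-r})$, with a constant independent of $\lambda$.
\end{theorem}

On a probability space this includes all bounded $f_1,f_2$. Theorem~\ref{t.convergence} follows at once from the next result, in which
\[
\|a\|_{V^r}=\sup_{n,\ t_0<\dots<t_n}\Big(|a(t_0)|^r+\sum_{j=1}^n|a(t_j)-a(t_{j-1})|^r\Big)^{1/r}.
\]

\begin{theorem}\label{t.main}
Suppose that either
\begin{itemize}
\item[(a)] $T_1,T_2$ are arbitrary commuting transformations and \eqref{e.triangle} holds; or
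\item[(b)] $T_1$ is invertible, $T_2=T_1^{-1}$, and \eqref{e.hexagon} holds.
\end{itemize}
Then, with constants depending only on the exponents,
\begin{align}
\sup_{\lambda>0}\big\|\lambda\,\N_\lambda(M_k[f_1,f_2])^{1/2}\big\|_{q}&\lesssim\|f_1\|_{p_1}\|f_2\|_{p_2},\label{e.jump}\\
\|M_k[f_1,f_2](x)\|_{L^q_x(V^r_k)}&\lesssim\|f_1\|_{p_1}\|f_2\|_{p_2}\qquad(r>2).\label{e.var}
\end{align}
\end{theorem}

Do--Oberlin--Palsson \cite{DOP} proved \eqref{e.var} in case (b) for sufficiently large $r$. Becker--Durcik \cite{BD} improved this to $1/r<\min(\frac12,\frac32-\frac1q)$, and Zeng--Fan \cite{ZF} then reached all $r>2$ and $q>2/3$, for the averages on $\R$ and finite $p_1,p_2$. Thus the new assertion in case (b) is the endpoint \eqref{e.jump}. In case (a) both estimates are new. The closest earlier result is that of Durcik--Kova\v c--\v Skreb--Thiele \cite{DKST}, where the variation is taken outside the $L^2$ norm.

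In case (a) the ranges of $r$ and of $(p_1,p_2,q)$ in \eqref{e.var} are optimal; see Section~\ref{s.sharp}. We do not settle case (b) for $1/2<q\le2/3$, and our method does not apply to three or more functions.

Theorem~\ref{t.main} will be transferred from an estimate on $\R^d$. Let
\begin{gather*}
A_t[f_1,f_2](\omega)=\frac1t\int_0^tf_1(\omega+yu_1)f_2(\omega+yu_2)\,dy,\\
W_n(a)=\sup_{t_0\le\dots\le t_n}\sum_{j=1}^n|a(t_j)-a(t_{j-1})| .
\end{gather*}

\begin{theorem}\label{t.count}
Suppose that either {\rm(a)} $d=2$, $u_1=(1,0)$, $u_2=(0,1)$ and \eqref{e.triangle} holds, or {\rm(b)} $d=1$, $u_1=1$, $u_2=-1$ and \eqref{e.hexagon} holds. Then, uniformly in $n\ge1$,
\[
\|W_n(A_t[f_1,f_2])\|_{L^q(\R^d)}\lesssim\sqrt n\,\|f_1\|_{p_1}\|f_2\|_{p_2}.
\]
\end{theorem}

Our starting point is the recent work of OpenAI \cite{O} on the triangular Hilbert transform. There the analogue of Theorem~\ref{t.count} for the odd kernel $1/y$ is proved at the single point $(p_1,p_2,q)=(3,3,\frac32)$, with $\sqrt n\log(2+n)$ in place of $\sqrt n$. We take the following ideas from that paper:
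\begin{itemize}
\item to estimate $W_n$, after rescaling the dual function by $\sqrt n$;
\item to bound a cyclic trace by the convexity gains of a matrix energy, formed from the two functions that share a variable;
\item to control the mixed terms by energies of single functions.
\end{itemize}
The energy in \cite{O} is $\tr T^{3/2}$. We use instead $\tr(T-\log(1+T))$, which allows us to treat each level of singular values separately. The new ingredients are a Bessel inequality for this energy that loses only logarithms when the functions depend on the scale (Proposition~\ref{p.bessel}), and a second one that gains the operator norm of a sparse function (Proposition~\ref{p.size}). The cost of shifting the kernel turns out to be logarithmic (Lemma~\ref{l.shift}), and this lets us treat the rough cutoff with no loss in $n$.

Several other ideas come from earlier work. Telescoping for entangled forms is due to Kova\v c \cite{K}, and the trace formulation appears in Kova\v c--Thiele--Zorin-Kranich \cite{KTZ}. Rough cutoffs were expanded into shifted kernels in \cite{DKST,BD}. Lemma~\ref{l.chain} is a Rademacher--Menshov type chaining. It plays the part that Bourgain's multi-frequency lemma \cite{B89} plays in \cite{L,DOP}. The final summation imitates the size and energy summation of Lacey--Thiele \cite{LT}, although no tiles or trees appear. For jump inequalities and real interpolation see Mirek--Stein--Zorin-Kranich \cite{MSZ}.

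\subsection{Outline of the paper}
Section~\ref{s.transfer} deduces Theorem~\ref{t.main} from Theorem~\ref{t.count}. In Section~\ref{s.linear} the latter is reduced to an estimate for functions bounded by indicators, and in Section~\ref{s.discrete} to a model form. Section~\ref{s.terms} rewrites the model form as a sum of traces, and Section~\ref{s.aux} collects two auxiliary lemmas. The Bessel inequalities are proved in Sections~\ref{s.bessel} and~\ref{s.size}, and Section~\ref{s.conclude} completes the proof.

\subsection{Notational convention}
We write $\jp\theta=1+|\theta|$ and $\widehat\phi(\xi)=\int\phi(y)e^{-2\pi iy\xi}dy$. The symbol $\avg$ denotes an average, and $I_-,I_+$ are the left and right halves of an interval $I$. Functions and sets in $\R^d$ are Borel. After Section~\ref{s.transfer} the letters $X,T,\lambda,\mu$ are used for other purposes.

\section{The transference argument}\label{s.transfer}

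\subsection{From $\R^d$ to dynamical systems}
Given $g_1,g_2$ on $\Z^d$, put $G_i(\omega)=g_i(\nu)$ if $|\omega-\nu-u_i/2|_\infty<1/4$ for some $\nu\in\Z^d$, and $G_i=0$ elsewhere. If $\omega=\nu+\omega'$ with $|\omega'|_\infty<1/8$, and $l\in\Z$, then
\[
\int_l^{l+1}G_1(\omega+yu_1)G_2(\omega+yu_2)\,dy=c(\omega')\,g_1(\nu+lu_1)g_2(\nu+lu_2).
\]
Here $c(\omega')\ge1/4$ is the measure of the set of $|z|<1/2$ with $|\omega'+zu_i|_\infty<1/4$ for $i=1,2$. Hence Theorem~\ref{t.count} holds for the discrete averages on $\Z^d$.

Now restrict to $k\le K$ and let $L$ be large. In case (a), apply the discrete estimate to $g_i(\nu)=f_i(T_1^{\nu_1}T_2^{\nu_2}x)$ on $[0,L+K)^2$. In case (b), apply it to $g_i(\nu)=f_i(T_1^\nu x)$ on $[-K,L+K)$. In both cases $g_i$ is extended by zero. Keep only the outputs $\nu\in[0,L)^d$, integrate the $q$-th power in $x$, and use H\"older's inequality. Dividing by $L^d$ and letting first $L$ and then $K$ tend to infinity, we get
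\begin{equation}\label{e.count-erg}
\|W_n(M_k[f_1,f_2])\|_{L^q(X)}\lesssim\sqrt n\,\|f_1\|_{p_1}\|f_2\|_{p_2}.
\end{equation}

\subsection{Variation and jumps}
Along any increasing sequence of times, the $j$-th largest increment of $a$ is at most $W_{2j}(a)/j$. Therefore
\[
\|a\|_{V^r}\lesssim|a(1)|+\sum_{l\ge0}2^{l/r-l}\,W_{2^{l+1}}(a).
\]
Since $M_1[f_1,f_2]=f_1f_2$ and $1/r<1/2$, \eqref{e.var} follows from \eqref{e.count-erg} and the $\min(1,q)$-triangle inequality.

For \eqref{e.jump}, normalize $\|f_i\|_{p_i}=1$ and let $t_l=2^{l/2}\lambda$. As $\N_\lambda\ge2^l$ implies $W_{2^{l+1}}\ge2^l\lambda$,
\[
\|\lambda\N_\lambda^{1/2}\|_q^q\lesssim\sum_{l\ge0}t_l^q\,\mu\{W_{2^{l+1}}\ge2^{l/2}t_l\}.
\]
In the $l$-th term split $f_i$ at height $t_l^{q/p_i}$. To the large part assign an exponent $\tilde p_i$ slightly below $p_i$, and to the small part one slightly above. (If $p_i=\infty$, do not split $f_i$, and omit its factor below.) For each of the resulting pairs $(\tilde f_1,\tilde f_2)$, with $1/\tilde q=1/\tilde p_1+1/\tilde p_2$, Chebyshev's inequality and \eqref{e.count-erg} bound the contribution to the $l$-th term by a constant times
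\[
t_l^{q-\tilde q}\prod_{i}\|\tilde f_i\|_{\tilde p_i}^{\tilde q}
=\prod_i\Big(t_l^{q(p_i-\tilde p_i)/p_i}\|\tilde f_i\|_{\tilde p_i}^{\tilde p_i}\Big)^{\tilde q/\tilde p_i}.
\]
Summing a geometric series under the integral, we see that each bracket has sum $O(\|f_i\|_{p_i}^{p_i})=O(1)$ over $l$. H\"older's inequality in $l$ now gives \eqref{e.jump}.

\subsection{Sharpness}\label{s.sharp}
The estimate \eqref{e.var} fails for $r=2$ already for linear averages \cite{JW}. Next let $X=\Z$, let $T_1$ be the shift, and let $f_2=1_{\{0\}}$. If $T_2=T_1$ and $f_1=f_2$, then $\sup_kM_k[f_1,f_2](x)=1/\jp x$ for $x\le0$, which excludes $q\le1$. If $T_2$ is the identity and $f_1$ is bounded with divergent Ces\`aro means, the variation is infinite at $x=0$. This excludes $p_1=\infty$, and by symmetry $p_2=\infty$.

\section{Linearization and interpolation}\label{s.linear}

\subsection{Linearization}
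Put $u_0=0$ and $\chi_t=t^{-1}1_{[0,t]}$. In Theorem~\ref{t.count} we may take the functions real and, by monotone convergence, restrict $t$ to a finite set. Fix measurable functions $t_0(\omega)\le\dots\le t_n(\omega)$ with values in this set, and measurable signs $a_j(\omega)$. It suffices to bound, uniformly in these choices, the bilinear operator dual to
\[
\Lambda(f_0,f_1,f_2)=\iint\kappa(\omega,y)\prod_{i=0}^2f_i(\omega+yu_i)\,dy\,d\omega,\qquad
\kappa=\sum_{j=1}^na_j(\chi_{t_j}-\chi_{t_{j-1}}).
\]

For distinct $i,j\in\{0,1,2\}$, an \emph{$(i,j)$-segment} is a set $\{\omega+x(u_i-u_j):x\in I\}$ with $I$ an interval. Its length is $|I|$, and averages and densities on it are taken with respect to $dx$.

Let $E_0,E_1,E_2$ have finite positive measures $m_0,m_1,m_2$. Arrange these as $m_{\min}\le\mmid\le m_{\max}$ and put $R=m_{\max}/m_{\min}$. We use one of two choices of parameters:
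\begin{align*}
&\text{(I)}&&\delta_{ij}=m_i/\max(m_i,m_j),&&\B=m_{\min};\\
&\text{(II)}&&\delta_{ij}=m_i/m_{\max},&&\B=m_{\min}(\mmid/m_{\max})^{1/2}.
\end{align*}

\begin{proposition}\label{p.restricted}
Make either choice, and let $C_0\ge1$ and $|f_i|\le1_{E_i}$. Assume:
\begin{itemize}
\item[$(*)$] whenever $\prod_lf_l(\omega+yu_l)\ne0$ and $i\ne j$, the set $E_i$ has density at most $C_0\delta_{ij}$ in each $(i,j)$-segment containing both $\omega+yu_i$ and $\omega+yu_j$.
\end{itemize}
Then $|\Lambda(f_0,f_1,f_2)|\lesssim_{C_0,\epsilon}\sqrt n\,R^\epsilon\B$ for every $\epsilon>0$.
\end{proposition}

\subsection{Restricted weak-type interpolation}
For $\alpha_0+\alpha_1+\alpha_2=1$ consider the inequality
\begin{equation}\label{e.alpha}
|\Lambda(f_0,f_1,f_2)|\le A\,m_0^{\alpha_0}m_1^{\alpha_1}m_2^{\alpha_2},\qquad|f_i|\le1_{E_i}.
\end{equation}
We use the interpolation theorem of \cite[Section 3]{MTT} in the following two forms.
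\begin{itemize}
\item If \eqref{e.alpha} holds with $A\lesssim_\alpha\sqrt n$ whenever all $\alpha_i>0$, then the bilinear operator has norm $O(\sqrt n)$ in the range \eqref{e.triangle}.
\item The same bound holds in the range \eqref{e.hexagon} if, in addition, the following is true for each $\alpha$ in the hexagon $\{-\frac12<\alpha_i<1\}$ with a negative coordinate $\alpha_a$. For all $E_0,E_1,E_2$ there is a set $\Omega$ with $|\Omega|\le m_a/2$ such that \eqref{e.alpha} holds with $A\lesssim_\alpha\sqrt n$ when $f_a$ vanishes on $\Omega$.
\end{itemize}
We verify these hypotheses using Proposition~\ref{p.restricted}.

\underline{Case 1: all $\alpha_i>0$.} Here $d$ may be $1$ or $2$. Let $A$ be the best constant in \eqref{e.alpha}. It is finite, since $|\Lambda|\le C_\kappa m_{\min}$. Use choice (I), and let $\Omega_j$ be the union, over $i\ne j$, of the $(i,j)$-segments in which $E_i$ has density greater than $C_0\delta_{ij}$. There are no such segments if $m_i\ge m_j$. So the Hardy--Littlewood inequality on lines gives $|\Omega_j|\le4m_j/C_0$.

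If each $f_j$ vanishes on $\Omega_j$, then $(*)$ holds. Also $R^\epsilon m_{\min}\le\prod m_i^{\alpha_i}$ for small $\epsilon$. Splitting each $f_j$ along $\Omega_j$, we obtain
\[
A\le C(C_0,\alpha)\sqrt n+A\sum_j(4/C_0)^{\alpha_j}.
\]
For large $C_0$ this gives $A\lesssim_\alpha\sqrt n$.

\underline{Case 2: $d=1$ and $\alpha_a<0$.} The other two coordinates lie in $(0,1)$. If $m_a<m_{\max}$, then $R^\epsilon m_{\min}\le\prod m_i^{\alpha_i}$ for small $\epsilon$, and Case 1 suffices.

If $m_a=m_{\max}$, use choice (II). Let $\Omega$ be the union, over $i\ne a$, of the intervals in which $E_i$ has density greater than $8m_i/m_a$. Then $|\Omega|\le m_a/2$. If an interval contains two of the points $\omega,\omega\pm y$, its threefold dilate contains all three. Hence $(*)$ holds with $C_0=24$ when $f_a$ vanishes on $\Omega$. Finally, $R^\epsilon\B\le\prod m_i^{\alpha_i}$ for small $\epsilon$, because $-\frac12<\alpha_i<1$.

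It remains to prove Proposition~\ref{p.restricted}. From now on we multiply the measure $d\omega$ by a constant so that
\[
m_{\min}=1;\qquad\text{then}\quad1\le m_i\le R,\quad R^{-1}\le\delta_{ij}\le1 .
\]
For $\{i,j,l\}=\{0,1,2\}$ put $S_i=(\delta_{ij}\delta_{il})^{1/2}$. With either choice of parameters,
\begin{equation}\label{e.parameters}
\delta_{ij}m_j=\delta_{ji}m_i,\qquad\text{and}\qquad\B=(m_im_j)^{1/2}S_l\ \text{ if }m_l=m_{\min}.
\end{equation}

\section{Discretization}\label{s.discrete}

Let $h=1_{[0,1/2]}-1_{[-1/2,0]}$, $\eta=h*h*h$, and $\eta_k=2^{-k}\eta(2^{-k}\cdot)$.

\begin{definition}
A sequence $(f_k)_{k\in\Z}$ of real functions on $\R^d$, only finitely many of them nonzero, is \emph{$i$-admissible} if for some $0<s\le1$:
\begin{itemize}
\item[(A1)] $|f_k|\le s$;
\item[(A2)] for $j\ne i$, the average of $|f_k|$ on each $(i,j)$-segment of length at least $2^{k-1}$ is at most $s\delta_{ij}$;
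\item[(A3)] $\sum_k\|f_k-f_{k-1}\|_1\le m_i/s$.
\end{itemize}
\end{definition}

Note that (A1) and (A3) imply $\|f_k\|_2^2\le m_i$.

\begin{theorem}\label{t.model}
If $(f_{i,k})_k$ is $i$-admissible for $i=0,1,2$, then for all $\theta\in\R$ and $\epsilon>0$
\[
\sum_k\Big|\iint\eta_k(y-2^k\theta)\prod_{i=0}^2f_{i,k}(\omega+yu_i)\,dy\,d\omega\Big|\lesssim_\epsilon\log^2(2+|\theta|)\,R^\epsilon\B .
\]
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{p.restricted}, assuming Theorem~\ref{t.model}]
Let $\tau=2nR^2$.

\underline{Step 1: decomposition of the kernel.} Choose a real Schwartz function $\psi$ with $\widehat\psi$ supported in $\{1/4\le|\xi|\le1\}$ and $\sum_k\widehat\psi(2^k\xi)=1$ for $\xi\ne0$. Put $\psi_k=2^{-k}\psi(2^{-k}\cdot)$. Since $\widehat h$ vanishes only on $2\Z$, we have $\psi=\eta*\Phi'$ for a real Schwartz function $\Phi$. Define
\[
\gamma(\rho,\theta)=1_{\rho\le\tau}\,\frac{\Phi(\theta)-\Phi(\theta-\rho)}\rho\qquad(\rho>0).
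\]
Then
\[
\sum_{k:\,2^{-k}t\le\tau}\chi_t*\psi_k(y)=\sum_k\int\gamma(2^{-k}t,\theta)\,\eta_k(y-2^k\theta)\,d\theta .
\]
The left side is a mollification of $\chi_t$ at a scale below $2t/\tau$, so it differs from $\chi_t$ by $O(1/\tau)$ in $L^1$. At the cost of an error $O(m_0n/\tau)=O(\B)$ in $\Lambda$, we may therefore replace $\kappa$ by
\[
\sum_k\int\beta_k(\omega,\theta)\eta_k(y-2^k\theta)\,d\theta,\qquad
\beta_k=\sum_{j=1}^na_j\big(\gamma(2^{-k}t_j,\theta)-\gamma(2^{-k}t_{j-1},\theta)\big).
\]

We have
\begin{align*}
|\gamma|&\lesssim\jp\rho^{-1}\big(\jp\theta^{-10}+\jp{\theta-\rho}^{-10}\big),\\
|\partial_\rho\gamma|&\lesssim\jp\rho^{-2}\jp\theta^{-10}+\jp\rho^{-1}\jp{\theta-\rho}^{-10}\qquad(\rho<\tau).
\end{align*}
So the total variation of $\gamma(\cdot,\theta)$, including the jump at $\tau$, is $O(w(\theta))$, where $w(\theta)=\jp\theta^{-1}\jp{\theta/\tau}^{-1}$. The same bounds give
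\[
\int\jp\theta^{1/2}|\gamma(\rho,\theta)-\gamma(2\rho,\theta)|\,d\theta\lesssim\min(\rho,\rho^{-1/2}),
\]
which is summable along any progression $\rho=2^{-k}t$. As the intervals $[t_{j-1},t_j]$ do not overlap, we conclude that for every $\omega$
\begin{equation}\label{e.beta}
|\beta_k|\lesssim w(\theta),\qquad\int\jp\theta^{1/2}\sum_k|\beta_k-\beta_{k-1}|\,d\theta\lesssim n .
\end{equation}
Moreover $\beta_k=0$ for very negative $k$, and $|\beta_k|\le C_\kappa2^{-k}\jp\theta^{-10}$ for large $k$. We may thus keep only a large finite interval of indices $k$, which preserves \eqref{e.beta}. All sequences below are set to zero outside this interval.

\underline{Step 2: removal of dense segments.} Call an $(i,j)$-segment \emph{heavy} if $E_i$ has density greater than $2C_0\delta_{ij}$ in it. Let $E_{i,k}$ consist of the points of $E_i$ that lie in no heavy $(i,j)$-segment, $j\ne i$, of length at least $2^{k-1}$. These sets increase with $k$. We estimate the error made by replacing each $f_i$ with $f_i1_{E_{i,k}}$ in the $k$-th term. Since
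\[
\int w(\theta)|\eta_k(y-2^k\theta)|\,d\theta\lesssim\sum_{b\ge0}\jp{2^b/\tau}^{-1}2^{-k-b}1_{|y|\le2^{k+b}},
\]
this error is at most a constant times
\begin{equation}\label{e.error}
\sum_i\sum_{b\ge0}\jp{2^b/\tau}^{-1}\sum_k\int_{E_i\setminus E_{i,k}}\ \avg_{|y|\le2^{k+b}}\ \prod_l|f_l(p+y(u_l-u_i))|\,dp .
\end{equation}

Suppose that the product is nonzero for some $|y|\le2^{k+b}$. A heavy $(i,j)$-segment through $p$ is then shorter than $|y|$. Otherwise we could extend it to reach $p+y(u_j-u_i)$, at most doubling its length, and this would contradict $(*)$. Hence $p\in E_{i,k+b+1}\setminus E_{i,k}$, which for fixed $p$ and $b$ happens for at most $b+1$ values of $k$. Also, by $(*)$ applied to $E_j$, the average in \eqref{e.error} is at most $C_0\delta_{ji}$ for either $j\ne i$. So the $i$-th part of \eqref{e.error} is $O(\log^2\tau\cdot\min_jm_i\delta_{ji})$.

With choice (I), this minimum is $m_{\min}$. With choice (II), there are no heavy $(i,j)$-segments if $m_i=m_{\max}$, and otherwise the minimum is $m_{\min}\mmid/m_{\max}$. In both cases the error is $O(\B\log^2\tau)$.

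\underline{Step 3: the main term.} A segment of length at least $2^{k-1}$ that meets $E_{i,k}$ is not heavy. Hence $f_i1_{E_{i,k}}/(2C_0)$ is $i$-admissible with $s=1$. We use this for $i=1,2$. For $i=0$, fix $\theta$ and put
\[
g_k=f_01_{E_{0,k}}\beta_k(\cdot,\theta),\qquad v(\theta)=\frac1{m_0}\int_{E_0}\sum_k|\beta_k-\beta_{k-1}|\,d\omega .
\]
Then $|g_k|\lesssim w1_{E_{0,k}}$ and $\sum_k\|g_k-g_{k-1}\|_1\lesssim m_0(w+v)$. So $g_k/\Gamma$ is $0$-admissible, with $s$ a constant multiple of $w/\Gamma$, if $\Gamma=C(w+\sqrt{wv})$ and $C$ is large. By Theorem~\ref{t.model}, the main term is at most a constant times $R^\epsilon\B$ times
\begin{align*}
\int\Gamma\log^2(2+|\theta|)\,d\theta
&\lesssim\log^3\tau+\Big(\int\frac{\log^4(2+|\theta|)}{\jp\theta^{3/2}}d\theta\Big)^{1/2}\Big(\int\jp\theta^{1/2}v\,d\theta\Big)^{1/2}\\
&\lesssim\log^3\tau+\sqrt n,
\end{align*}
by \eqref{e.beta}. Since $\log^3\tau\lesssim_\epsilon\sqrt nR^\epsilon$, the proposition follows.
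\end{proof}

\section{Terminology of boxes and operators}\label{s.terms}

Intervals carry normalized Lebesgue measure, all function spaces are real, and an integral operator is identified with its kernel. We write $\|\cdot\|$ for the operator norm on $L^2$ and $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm. Let $D_I$ be multiplication by $\pm1$ on $I_\pm$.

For $\omega\in\R^d$ and $(x_0,x_1,x_2)\in\R^3$ consider
\begin{equation}\label{e.kernel}
f_{i,k}\Big(\omega+\sum_{j\ne i}x_j(u_i-u_j)\Big).
\end{equation}
This does not depend on $x_i$. Given intervals $I_0,I_1,I_2$, it is therefore the kernel of an operator $F_i:L^2(I_{i+2})\to L^2(I_{i+1})$, with indices taken mod $3$. The argument in \eqref{e.kernel} equals $\omega-\sum_jx_ju_j+yu_i$, where $y=x_0+x_1+x_2$. So if the three intervals have length $2^k$ and their centers add up to $2^k\theta$, then
\begin{equation}\label{e.trace}
\iint\eta_k(y-2^k\theta)\prod_if_{i,k}(\omega+yu_i)\,dy\,d\omega=\int\tr(D_{I_1}F_0D_{I_2}F_1D_{I_0}F_2)\,d\omega .
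\end{equation}
By (A2) and Schur's test, $\|F_i\|\le S_i$ when both of its intervals have length at least $2^{k-1}$.

Most of our estimates involve two functions only. Fix $\{i,j,l\}=\{0,1,2\}$ and write $(x,y,z)=(x_l,x_j,x_i)$. Denote the kernels \eqref{e.kernel} of $f_{i,k}$ and $f_{j,k}$ by $F_k(x,y)$ and $H_k(x,z)$. For intervals $I,J,K$ in the variables $x,y,z$ we obtain operators $F:L^2(J)\to L^2(I)$ and $H:L^2(K)\to L^2(I)$. We put
\[
X(I,J)=FF^*,\qquad Y(I,K)=HH^* .
\]
The dependence on $\omega$, and often on $k$, is suppressed. Three facts will be used repeatedly.

\emph{Translation.} Translating $I,J,K$ by amounts that add up to zero is equivalent to translating $\omega$, so it does not change integrals in $\omega$. If only one of $F,H$ is involved, the same is true of arbitrary translations.

\emph{Splitting $J$.} We have $X(I,J_\pm)=X(I,J)\pm FD_JF^*$.

\emph{Splitting $I$.} Identifying $L^2(I)$ with $L^2(I_-)\oplus L^2(I_+)$, we have
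\begin{equation}\label{e.split}
X(I_-,J)\oplus X(I_+,J)=X(I,J)+D_IX(I,J)D_I .
\end{equation}
The same splitting identities hold for $Y$.

For a nonnegative trace class operator $T$ on $L^2(I)$ define
\[
P(T)=T(1+T)^{-1},\quad\E(T)=\tr\big(T-\log(1+T)\big),\quad\G_I(T)=\tr\big(P(T)D_IP(T)D_I\big).
\]
The function $\E$ is convex with derivative $P$, and $0\le\E(T)\le\tr T$. The function $P$ is operator monotone, and $P(cT)\le cP(T)$ for $c\ge1$. In particular, $T\le cT'$ implies $\G_I(T)\le c^2\G_I(T')$.

\section{Auxiliary estimates}\label{s.aux}

\begin{lemma}\label{l.matrix}
Let $T,T'\ge0$ be of trace class.
\begin{itemize}
\item[(i)] $\E(T+T')\ge\E(T)+\E(T')+\tr(P(T)P(T'))$.
\item[(ii)] Let $-T\le\Delta\le T$ and $Z=(1+T)^{-1/2}\Delta(1+T)^{-1/2}$. Then
\begin{gather*}
\tfrac12\|Z\|_\HS^2\le\tfrac12\big(\E(T+\Delta)+\E(T-\Delta)\big)-\E(T)\lesssim\log(2+\|T\|)\|Z\|_\HS^2,\\
\|P(T\pm\Delta)-P(T)\|_\HS\le\|Z\|_\HS .
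\end{gather*}
\item[(iii)] If $T=\lambda FF^*$ and $\Delta=\lambda FD_JF^*$, then $\|Z\|_\HS^2=\G_J(\lambda F^*F)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $P=P(T)$ and $P'=P(T')$. From $(1+T)^{-1}(1+T+T')(1+T')^{-1}=1-PP'$ we get
\[
\E(T+T')-\E(T)-\E(T')=-\log\det(1-P^{1/2}P'P^{1/2})\ge\tr(PP').
\]
In (ii) the convexity gap equals $-\frac12\log\det(1-Z^2)$, and $\|Z\|\le\|T\|/(1+\|T\|)$. This gives the first line. Next, $P(T+\Delta)-P(T)=UZU^*$ with $U=(1+T)^{-1/2}(1+Z)^{-1/2}$, and $UU^*=(1+T+\Delta)^{-1}\le1$. The other sign is symmetric. Part (iii) follows from $\lambda F^*(1+\lambda FF^*)^{-1}F=P(\lambda F^*F)$.
\end{proof}

The next lemma splits a sequence into layers. Every layer but the last changes along whole segments at once, and the last is small on every segment.

\begin{lemma}\label{l.chain}
Let $(f_k)$ be $i$-admissible with parameter $s$. Let $v\in\R^d\setminus\{0\}$, $k_0\in\Z$, $L\ge1$, and put
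\[
\mathcal A_kg(\omega)=\Big(\avg_{0\le x\le2^{k+k_0}}|g(\omega+xv)|^2\Big)^{1/2}.
\]
Then $f_k=\sum_{\nu=1}^{L+1}g_k^\nu$, where $|g_k^\nu|\le2s$, $\|g_k^\nu\|_2^2\lesssim m_i$, and
\begin{gather}
\mathcal A_kg_k^\nu+\mathcal A_kg_{k-1}^\nu\lesssim2^{-\nu}s,\qquad\sum_k\|g_k^\nu-g_{k-1}^\nu\|_1\lesssim m_i/s,\label{e.chain1}\\
\sum_k\int\mathcal A_k(g_k^\nu-g_{k-1}^\nu)\,d\omega\lesssim2^\nu m_i/s\qquad(\nu\le L).\label{e.chain2}
\end{gather}
\end{lemma}

\begin{proof}
Parametrize the lines in direction $v$ from a transversal hyperplane, and let $\mathcal I_k$ be their partition into dyadic segments of length $2^{k+k_0}$. Put $f_k^0=0$. For $1\le\nu\le L$, start with $f_k^\nu=0$ for very negative $k$. On each segment of $\mathcal I_k$, set $f_k^\nu=f_k$ if the average of $|f_k-f_{k-1}^\nu|^2$ there exceeds $(2^{-\nu}s)^2$, and set $f_k^\nu=f_{k-1}^\nu$ otherwise.

A segment of length $2^{k+k_0}$ is covered by two members of $\mathcal I_k$. Hence $\mathcal A_k(f_k-f_k^\nu)\lesssim2^{-\nu}s$, and this is also true for $\nu=0$. At each point, $(f_k^\nu)_k$ runs through a subsequence of $(f_k)_k$, with repetitions. So it satisfies (A1) and (A3), and therefore
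\[
\sum_k\|f_k^\nu-f_{k-1}^\nu\|_2^2\le2m_i .
\]
On a member of $\mathcal I_k$, the root mean square of $f_k^\nu-f_{k-1}^\nu$ is either zero or greater than $2^{-\nu}s$. Consequently
\[
\int\mathcal A_k(f_k^\nu-f_{k-1}^\nu)\,d\omega\lesssim2^\nu s^{-1}\|f_k^\nu-f_{k-1}^\nu\|_2^2 .
\]
Now take $g_k^\nu=f_k^\nu-f_k^{\nu-1}$ for $\nu\le L$, and $g_k^{L+1}=f_k-f_k^L$. The bound for $\mathcal A_kg_{k-1}^\nu$ follows from the one for $\mathcal A_{k-1}g_{k-1}^\nu$ by halving the segment.
\end{proof}

\section{A variation-norm Bessel inequality}\label{s.bessel}

In this section $N\ge1$, $\lambda=N/m_i$ and $\lambda'=N/m_j$. Sums in $k$ run over a finite interval outside which all the sequences vanish.

\begin{proposition}\label{p.bessel}
\begin{itemize}
\item[(a)] If $|I|=2^{k+k_1}$ and $|J|=2^{k+k_2}$, then, uniformly in $k_1,k_2\in\Z$,
\[
\sum_k\int\G_I(\lambda F_kF_k^*)+\G_J(\lambda F_k^*F_k)\,d\omega\lesssim N\log^C(2+N).
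\]
\item[(b)] If $I,J,K$ are centered at $0$, with $|I|=2^k$ and $|J|=|K|=2^{k+1}$, then
\[
\sum_k\int\G_I\big(\lambda X_k(I,J)+\lambda'Y_k(I,K)\big)\,d\omega\lesssim N\log^C(2+N).
\]
\end{itemize}
\end{proposition}

\begin{proof}
By symmetry we treat only the first term in (a). In both parts let $a_k=2^{k+k_0}$ be half the stated length of $I$. Choose $L\approx\log(2+N)$ with $2^{-L}(LN)^{1/2}\le1$. Apply Lemma~\ref{l.chain} to each of the two sequences, with $v$ the direction in which $x$ moves the argument in \eqref{e.kernel}. This gives $F_k=\sum_\nu F_k^\nu$ and $H_k=\sum_\nu H_k^\nu$. Put
\[
\widehat X_k=\lambda\sum_\nu F_k^\nu F_k^{\nu*},\qquad\widehat Y_k=\lambda'\sum_\nu H_k^\nu H_k^{\nu*}.
\]
By Cauchy--Schwarz, $\lambda X_k\le(L+1)\widehat X_k$ and $\lambda'Y_k\le(L+1)\widehat Y_k$. It therefore suffices to prove the estimates for these larger operators. They satisfy the splitting identities of Section~\ref{s.terms}.

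Let $T_k$ be any one of $\widehat X_k$, $\widehat Y_k$, $\widehat X_k+\widehat Y_k$. Its kernel and its norm are $O(LN)$. For $|I|=a$ and $|J|=|K|=b$, with centers adding up to $c$, set
\[
e_k(a,b;c)=\int\E(T_k)\,d\omega .
\]
Then $0\le e_k\le\int\tr T_k\,d\omega\lesssim LN$. We omit $c$ when $c=0$.

\underline{Step 1: the cost of changing $k$.} We claim that whenever $b_k/a_k$ is constant,
\begin{equation}\label{e.telescope}
\sum_k\big(e_k(a_k,b_k)-e_k(2a_k,2b_k)\big)\lesssim LN .
\end{equation}
After shifting the index in the second term, it suffices to bound $\sum_k(e_k-e_{k-1})(a_k,b_k)$ from above. By convexity,
\[
\E(T_k)-\E(T_{k-1})\le\tr\big(P(T_k)(T_k-T_{k-1})\big).
\]
The $\nu$-th layer of $F$ contributes to the right side
\[
\lambda\avg_{y\in J}\big\langle(F_k^\nu-F_{k-1}^\nu)(\cdot,y),\ P(T_k)(F_k^\nu+F_{k-1}^\nu)(\cdot,y)\big\rangle_{L^2(I)} .
\]
For $\nu\le L$ we use $\|P(T_k)\|\le1$, \eqref{e.chain1} and \eqref{e.chain2}. After integration in $\omega$ and summation in $k$, this gives $O(\lambda\cdot2^\nu m_is^{-1}\cdot2^{-\nu}s)=O(N)$.

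For $\nu=L+1$, write $T_k=VV^*$, where $V$ is the row of operators appearing in its definition. The rows of the kernel of $V$ have squared $L^2$ norm $O(LN)$. Since $P(T_k)=V(1+V^*V)^{-1}V^*$, it maps $L^2(I)$ to $L^\infty(I)$ with norm $O((LN)^{1/2})$. By \eqref{e.chain1}, the last layer contributes $O(\lambda\cdot m_is^{-1}\cdot(LN)^{1/2}2^{-L}s)=O(N)$. The layers of $H$ are treated in the same way, and \eqref{e.telescope} follows.

\underline{Step 2: one function.} By \eqref{e.split} and Lemma~\ref{l.matrix}(i) with $T'=D_ITD_I$, for $|I|=2a$ we have
\begin{equation}\label{e.row}
e_k(2a,b)+\tfrac12\int\G_I(T_k)\,d\omega\le\tfrac12\sum_\pm e_k(a,b;\pm a/2).
\end{equation}
Take $T_k=\widehat X_k$, so that $e_k$ does not depend on $c$. For $|I|=a_k$ and $|J|=2b$, let $Z_X$ be the operator of Lemma~\ref{l.matrix}(ii) associated with $T\pm\Delta=\widehat X_k(I,J_\pm)$. Then
\[
e_k(a_k,2b)+\tfrac12\int\|Z_X\|_\HS^2\,d\omega\le e_k(a_k,b).
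\]
Combine this with \eqref{e.row}, used with $2b$ in place of $b$, and with \eqref{e.telescope}. This proves (a). It also shows that, with $Z_Y$ defined analogously, the quantities
\[
\mathcal D_k(b)=\log(2+LN)\int\|Z_X\|_\HS^2+\|Z_Y\|_\HS^2\,d\omega
\]
satisfy $\sum_k\mathcal D_k(b_k)\lesssim L^2N$ whenever $b_k/a_k$ is constant.

\underline{Step 3: two functions.} Take $T_k=\widehat X_k+\widehat Y_k$ and $a=a_k$. Let $|I|=a$ and $|J|=|K|=2b$. The operator $T_k(I,J,K)$ is the midpoint of the operators for $(J_+,K_-)$ and $(J_-,K_+)$. It is also the midpoint of those for $(J_+,K_+)$ and $(J_-,K_-)$. In both cases the operator $Z$ of Lemma~\ref{l.matrix}(ii) satisfies $\|Z\|_\HS\le\|Z_X\|_\HS+\|Z_Y\|_\HS$, because $T_k\ge\widehat X_k$ and $T_k\ge\widehat Y_k$. The two splittings give, respectively,
\begin{gather*}
e_k(a,2b;c)\le e_k(a,b;c)\le e_k(a,2b;c)+C\mathcal D_k(b),\\
\tfrac12\sum_\pm e_k(a,b;c\pm b)\le e_k(a,2b;c)+C\mathcal D_k(b).
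\end{gather*}
Now let $I,J,K$ be as in (b). Starting from \eqref{e.row}, we obtain
\begin{align*}
e_k(2a,4a)+\tfrac12\int\G_I(T_k)\,d\omega
&\le\tfrac12\sum_\pm e_k(a,4a;\pm a/2)\le\tfrac12\sum_\pm e_k(a,a/2;\pm a/2)\\
&\le e_k(a,a)+C\mathcal D_k(a/2)\\
&\le e_k(a,2a)+C\mathcal D_k(a/2)+C\mathcal D_k(a).
\end{align*}
Summing in $k$, and using \eqref{e.telescope} with $b_k=2a_k$, proves (b).
\end{proof}

\begin{lemma}\label{l.shift}
Let $|I|=|J|=2^k$ and $J'=J+n_02^k$, where $n_0\in\Z$. Then
\[
\sum_k\int\|P(\lambda X_k(I,J))-P(\lambda X_k(I,J'))\|_\HS^2\,d\omega\lesssim\log^2(2+|n_0|)\,N\log^C(2+N).
\]
\end{lemma}

\begin{proof}
Both $J$ and $J'$ are obtained from one interval by $O(\log(2+|n_0|))$ successive halvings. Consider a step in which an interval $\widetilde J$ is halved. By Lemma~\ref{l.matrix}(ii) and (iii), the change in $P(\lambda X)$ has squared Hilbert--Schmidt norm at most $\G_{\widetilde J}(\lambda F^*F)$, with $F$ taken on $I\times\widetilde J$. Apply Proposition~\ref{p.bessel}(a) to each step and use Minkowski's inequality.
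\end{proof}

\section{A Bessel inequality with a size gain}\label{s.size}

Proposition~\ref{p.bessel} makes no use of the bound $\|H\|\le S_j$. The following estimate does.

\begin{proposition}\label{p.size}
If $I,J,K$ are centered at $0$, with $|I|=|K|=2^k$ and $|J|=2^{k+1}$, then for every $\epsilon>0$
\[
\sum_k\int\|F_k^*D_IH_k\|_\HS^2\,d\omega\lesssim_\epsilon R^\epsilon m_iS_j^2 .
\]
\end{proposition}

\begin{proof}
Write $a=2^{k-1}$, $B=H/S_j$ and $\mathcal L=\log^C(2+R)$. All intervals below have length at least $a$. By (A2), $BB^*$ has norm at most $1$ on $L^1(I)$, $L^2(I)$ and $L^\infty(I)$, and the kernel of $X$ is bounded by $\delta_{ij}$. For $0\le t\le1/4$ let
\[
Q=Q(I,K)=(1-tBB^*)^{-1}.
\]
This has norm at most $4/3$ on the same three spaces.

Since $BB^*\le2P(BB^*)$ and $B^*B\le2P(B^*B)$, Proposition~\ref{p.bessel}(a), applied to $H$ with $N=m_jS_j^{-2}\le R^3$, gives the crude bound
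\begin{equation}\label{e.crude}
\sum_k\int\|B^*D_IB\|_\HS^2+\|BD_KB^*\|_\HS^2\,d\omega\lesssim R^4
\end{equation}
whenever $|I|/a$ and $|K|/a$ are fixed in $\{1,2\}$.

For a weight $w$, let $X_w(I)$ be the operator with kernel $\int w(y)F(x,y)F(x',y)\,dy$. For $I,K$ centered at $0$, of lengths $b,b'$, put
\[
z_k(b,b';w)=\int\tr\big(X_w(I)Q(I,K)\big)\,d\omega .
\]
This is linear in $w$. Let $w_b=b^{-1}1_{[-b/2,b/2]}$. Then $0\le z_k(b,b;w_{2b})\lesssim m_i$.

\underline{Step 1: the cost of changing $k$.} On a box with $|I|=|K|=a$ and $|J|=2a$, the difference $\tr(X_kQ_k)-\tr(X_{k-1}Q_{k-1})$ equals
\[
\big\langle F_k-F_{k-1},Q_k(F_k+F_{k-1})\big\rangle_\HS+t\tr\big(Q_{k-1}X_{k-1}Q_k(B_kB_k^*-B_{k-1}B_{k-1}^*)\big).
\]
Let $s,s'$ be the admissibility parameters of the two sequences. The first term is $O(s\|F_k-F_{k-1}\|_{L^1(I\times J)})$. In the second, the kernel of $Q_{k-1}X_{k-1}Q_k$ is $O(\delta_{ij})$. By (A2) in the variable $x$,
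\[
\|B_kB_k^*-B_{k-1}B_{k-1}^*\|_{L^1(I\times I)}\le2S_j^{-2}s'\delta_{jl}\|H_k-H_{k-1}\|_{L^1(I\times K)} .
\]
By (A3) and \eqref{e.parameters}, the total over $\omega$ and $k$ is $O(m_i+\delta_{ij}m_j/\delta_{ji})=O(m_i)$. Therefore
\begin{equation}\label{e.ztelescope}
\sum_k\big(z_k(a,a;w_{2a})-z_k(2a,2a;w_{4a})\big)\lesssim m_i .
\end{equation}

\underline{Step 2: the gains from splitting.} Define
\[
\A w=\tfrac12\big(w(\cdot-\tfrac a2)+w(\cdot+\tfrac a2)\big),\qquad\nabla w=\tfrac12\big(w(\cdot-\tfrac a2)-w(\cdot+\tfrac a2)\big).
\]
First split $I$ in the box of the proposition, and let $Y'=tD_IBB^*D_I$. By \eqref{e.split},
\[
\tfrac12\sum_\pm\tr\big(X(I_\pm,J)Q(I_\pm,K)\big)=\tr\big(X(1-tBB^*-Y')^{-1}\big)\ge\tr(XQ)+\tr(XQY'Q).
\]
Translating $I_\pm$ back to the origin, we get
\begin{equation}\label{e.zrow}
z_k(2a,2a;w_{4a})+t\,\mathcal R_k\le z_k(a,2a;\A w_{4a}),\qquad\mathcal R_k=\int\|F^*QD_IB\|_\HS^2\,d\omega .
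\end{equation}

Until the end of Step 3, let $I=[-a/2,a/2]$ and $K=[-a,a]$. Put
\[
Q_\pm=Q(I,K_\pm),\qquad\Delta=\tfrac12(Q_+-Q_-),\qquad Z=tQ^{1/2}BD_KB^*Q^{1/2}.
\]
Then $\|Z\|\le1/3$ and $Q_\pm=Q^{1/2}(1\mp Z)^{-1}Q^{1/2}$. So
\[
\Delta=Q^{1/2}Z(1-Z^2)^{-1}Q^{1/2},\qquad\tfrac12(Q_++Q_-)-Q=Q^{1/2}Z^2(1-Z^2)^{-1}Q^{1/2}\ge\tfrac12\Delta^2 .
\]
It follows that
\begin{equation}\label{e.zcol}
z_k(a,2a;\A w_{4a})+\tfrac12\mathcal S_k\le z_k(a,a;\A^2w_{4a}),\qquad\mathcal S_k=\int\tr(X_{\A w_{4a}}\Delta^2)\,d\omega .
\end{equation}
Also $\|\Delta\|_\HS\lesssim\|BD_KB^*\|_\HS$.

\underline{Step 3: restoring the weight.} We have $\A^2=1+\nabla^2$, $w_{2a}=\A w_a$ and $w_{4a}=(1+2\nabla^2)w_{2a}$. Hence
\[
\A^2w_{4a}-w_{2a}=\nabla w',\qquad w'=(3+2\nabla^2)\A\nabla w_a .
\]
Moving the translations in the outer $\nabla$ from the weight to the variable $z$ gives
\[
z_k(a,a;\nabla w')=\int\tr(X_{w'}\Delta)\,d\omega .
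\]
Here $X_{w'}$ is a fixed linear combination of the operators $V=FD_JF^*$, where $J$ has length $2a$ and center $\pm a/2$ or $\pm3a/2$. On each of these intervals $\A w_{4a}\ge1/(8a)$, so $X(I,J)\le4X_{\A w_{4a}}$.

Fix such a $J$ and let $\rho=R^{-4}$. In an orthonormal eigenbasis of $X=X(I,J)$, with eigenvalues $\mu_\alpha\in[0,1]$, Cauchy--Schwarz gives
\[
|\tr(V\Delta)|\le\Big(\sum_{\alpha,\beta}\frac{V_{\alpha\beta}^2}{\mu_\alpha+\mu_\beta+\rho}\Big)^{1/2}\big(2\tr(X\Delta^2)+\rho\|\Delta\|_\HS^2\big)^{1/2}.
\]
Let $\lambda$ run over the powers of two in $[1,1/\rho]$. By Lemma~\ref{l.matrix}(iii), the first sum is at most a constant times
\[
\sum_\lambda\sum_{\alpha,\beta}\frac{\lambda V_{\alpha\beta}^2}{(1+\lambda\mu_\alpha)(1+\lambda\mu_\beta)}=\sum_\lambda\lambda^{-1}\G_J(\lambda F^*F).
\]
By Proposition~\ref{p.bessel}(a), its total over $\omega$ and $k$ is $O(m_i\mathcal L)$. Together with \eqref{e.crude}, this yields
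\[
\sum_k|z_k(a,a;\nabla w')|\lesssim(m_i\mathcal L)^{1/2}\Big(1+\sum_k\mathcal S_k\Big)^{1/2}.
\]
Now add \eqref{e.zrow} and \eqref{e.zcol}, sum in $k$, and use \eqref{e.ztelescope}. The finite quantity $\sum_k\mathcal S_k$ can be absorbed, and we obtain
\begin{equation}\label{e.twisted}
\sum_k\mathcal R_k\lesssim t^{-1}m_i\mathcal L\qquad(0<t\le1/4).
\end{equation}

\underline{Step 4: extrapolation to $t=0$.} Return to the boxes of the proposition. Regard $\varphi(t)=F^*(1-tBB^*)^{-1}D_IB$ as an element of the Hilbert space with squared norm $\sum_k\int\|\cdot\|_\HS^2\,d\omega$. For an integer $\nu\ge1$,
\[
\varphi^{(\nu)}(t)=\nu!\,F^*Q^{\nu+1}(BB^*)^\nu D_IB .
\]
Since $\|F\|\le1$, \eqref{e.crude} shows that $\|\varphi^{(\nu)}\|\lesssim_\nu R^2$ on $[0,1/4]$. The $\nu$-th finite difference of $\varphi$ at $0$, with step $t=R^{-2/\nu}/(4\nu)$, therefore has norm $O_\nu(t^\nu R^2)=O_\nu(1)$. Using \eqref{e.twisted} at $t,2t,\dots,\nu t$, we conclude that
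\[
\|\varphi(0)\|^2\lesssim_\nu R^{2/\nu}m_i\mathcal L .
\]
Taking $\nu$ large finishes the proof.
\end{proof}

\section{Concluding the proof of Theorem~\ref{t.model}}\label{s.conclude}

For $N=1,2,4,\dots$ let
\[
\sigma_i(N)=\min\big(S_i,(m_i/N)^{1/2}\big).
\]
We first combine the two Bessel inequalities. We use the notation of Section~\ref{s.terms}, with $\lambda=N/m_i$ and $\lambda'=N/m_j$.

\begin{lemma}\label{l.level}
Let $I,J,K$ have length $2^k$, with centers adding up to $2^k\theta$. Let $U$ be $\sigma_j(N)^{-1}$ times the part of the singular value decomposition of $H_k$ with singular values at most $\sigma$, for some $\sigma\le\sigma_j(N)$. Then
\[
\sum_k\int\|P(\lambda X_k(I,J))D_IU\|_\HS^2\,d\omega\lesssim_\epsilon\log^2(2+|\theta|)\,R^\epsilon N\log^C(2+N).
\]
\end{lemma}

\begin{proof}
We may center $I$ and $K$ at $0$. Let $J^*=K^*=[-2^k,2^k]$. There is an integer $|n_0|\le|\theta|+1$ with $J'=J+n_02^k\subset J^*$. Since $\|U\|\le1$, Lemma~\ref{l.shift} allows us to replace $J$ by $J'$. Moreover,
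\[
P(\lambda X(I,J'))^2\le P(\lambda X(I,J'))\le2P(\lambda X(I,J^*)).
\]
So it suffices to estimate the total of $\tr\big(P(\lambda X(I,J^*))D_IUU^*D_I\big)$.

Suppose first that $\sigma_j(N)^2=m_j/N$. Then $UU^*\le2P(\lambda'Y(I,K))\le4P(\lambda'Y(I,K^*))$. The trace is at most $4\G_I(\lambda X(I,J^*)+\lambda'Y(I,K^*))$, and Proposition~\ref{p.bessel}(b) applies.

Otherwise $\sigma_j(N)=S_j$ and $UU^*\le S_j^{-2}HH^*$. As $P(\lambda X)\le\lambda X$, the trace is at most $\lambda S_j^{-2}\|F^*D_IH\|_\HS^2$, with $F$ taken on $I\times J^*$. By Proposition~\ref{p.size}, the total is $O(R^\epsilon N)$.
\end{proof}

We turn to the trace in \eqref{e.trace}. Let $F_i^N$ be the part of the singular value decomposition of $F_i$ with singular values at most $\sigma_i(N)$. Then $F_i^1=F_i$, because $\|F_i\|\le S_i=\sigma_i(1)$. The trace formed with $F_0^N,F_1^N,F_2^N$ tends to zero as $N\to\infty$. By telescoping, the original trace is a sum over $N$ of three traces. In each of them one factor is $F_i^N-F_i^{2N}$, and each other factor is $F_j^N$ or $F_j^{2N}$; we denote such a factor by $F_j^\bullet$.

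The difference $F_i^N-F_i^{2N}$ vanishes unless $\sigma_i(2N)^2=m_i/(2N)$. In that case each of its nonzero singular values $\mu$ satisfies $\mu\le\sigma_i(N)$ and $\lambda\mu^2>1/2$, where $\lambda=N/m_i$. Hence
\[
F_i^N-F_i^{2N}=P(\lambda F_iF_i^*)\,W\,P(\lambda F_i^*F_i),\qquad\|W\|\le9\sigma_i(N).
\]
For $i=0$, the corresponding trace is thus at most
\[
9\sigma_0(N)\,\big\|P(\lambda F_0F_0^*)D_{I_1}(F_2^\bullet)^*\big\|_\HS\,\big\|P(\lambda F_0^*F_0)D_{I_2}F_1^\bullet\big\|_\HS
\]
in absolute value. The cases $i=1,2$ follow by cyclic symmetry. Apply Cauchy--Schwarz in $(k,\omega)$, and then Lemma~\ref{l.level} to each of the two factors. The left side of Theorem~\ref{t.model} is then at most a constant times
\[
\log^2(2+|\theta|)\,R^\epsilon\sum_NN\log^C(2+N)\,\sigma_0(N)\sigma_1(N)\sigma_2(N).
\]

Let $m_l=m_{\min}=1$, and let $i,j$ be the other two indices. We have $N\sigma_i(N)\sigma_j(N)\le(m_im_j)^{1/2}$ and $S_l\ge1/R$. So the last sum is at most
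\[
(m_im_j)^{1/2}\sum_N\log^C(2+N)\min(S_l,N^{-1/2})\lesssim(m_im_j)^{1/2}S_l\log^{C+1}(2+R).
\]
By \eqref{e.parameters} this is $O_\epsilon(R^\epsilon\B)$. Theorem~\ref{t.model} follows, and with it Theorems~\ref{t.count}, \ref{t.main} and~\ref{t.convergence}. \qed

\end{document}
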